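\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Rl}{\mathcal R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\qc}{\mathrm{qc}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
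\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{Im}

\title[Young measures generated by curvature]{Young measures generated by curvature tensors and the $C^0$-closure of curvature conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the Young measures generated by the curvature tensors of uniformly convergent Riemannian metrics whose curvature is bounded in $L^p$, for every $1<p<\infty$ and in every dimension. Their barycenter is the curvature of the limit metric, and the only other restriction is Jensen's inequality for the integrands that are quasiconvex with respect to the linearized Bianchi identity. The same holds for Einstein tensors when only the Ricci curvature is bounded in $L^p$. This solves the integral form of the $C^0$-closure problem for all compact curvature conditions, convex or not, and gives the lower semicontinuous envelope of all coercive curvature functionals with $p$-growth. The main tool is a gauge theorem that remains valid below the critical exponent $n/2$.
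\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The curvature of a Riemannian metric depends on two derivatives of the metric. Nevertheless, some information about it survives when smooth metrics $g_k$ converge only uniformly to a smooth metric $g$. This is classical for upper and lower bounds on the sectional curvature and for lower bounds on the Ricci curvature, and it is a theorem of \textsc{Gromov}~\cite{Gr} for lower bounds on the scalar curvature. Upper bounds on the scalar curvature, in contrast, are lost completely in dimensions $n\ge3$, as shown by \textsc{Lohkamp}~\cite{Lo}. These results lead to two general questions.
\begin{enumerate}[(1)]
\item The \emph{$C^0$-closure problem}: given a set $K$ of curvature tensors, which metrics are uniform limits of metrics whose curvature lies in, or approaches, the set $K$?
\item The \emph{relaxation problem}: which functionals $\int_M f(\Rm(g))\dd V_g$ are lower semicontinuous under uniform convergence, and what is the envelope of the others?
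\end{enumerate}
Both can be answered once one knows which \emph{Young measures}, that is, which limiting distributions of values $(\nu_x)_{x\in M}$, are generated by the tensors $\Rm(g_k)$.

In coordinates, the curvature of $g=\delta+h$ is
\begin{equation}\label{eq:Rm}
\begin{aligned}
\Rm_{ijkl}&=(\Rl h)_{ijkl}+g_{ab}\big(\Gamma^a_{jk}\Gamma^b_{il}-\Gamma^a_{jl}\Gamma^b_{ik}\big),\\
(\Rl h)_{ijkl}&\coloneqq\tfrac12\big(\partial_j\partial_kh_{il}+\partial_i\partial_lh_{jk}-\partial_i\partial_kh_{jl}-\partial_j\partial_lh_{ik}\big).
\end{aligned}
\end{equation}
The linear part satisfies a constant-coefficient PDE, the linearized second Bianchi identity, and the oscillations of such fields are well understood. The difficulty lies in the quadratic part. Uniform convergence gives no bound on the Christoffel symbols, which can be arbitrarily large even for flat metrics.

Our main result, Theorem~\ref{thm:char}, shows that the linear theory gives the right answer as soon as the curvature is bounded in $L^p$ for some $p>1$. A family $(\nu_x)$ with finite $p$-th moment is generated by the curvatures of such a sequence if and only if
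\[
f(\Rm(g)(x))\le\int f\dd\nu_x\qquad\text{for all quasiconvex $f$ with $p$-growth}
\]
at almost every $x$. We deduce the solution of~(2) for coercive integrands (Theorem~\ref{thm:relax}) and the solution of~(1) for all compact sets $K$, with the distance to $K$ measured in $L^p$ (Theorem~\ref{thm:closure}).

\subsection{State of the art}
\textsc{Bamler}~\cite{Ba} reproved Gromov's theorem with the Ricci--DeTurck flow, whose theory for rough data is due to \textsc{Simon}~\cite{Si} and \textsc{Koch \& Lamm}~\cite{KL}. That argument relies on the condition being preserved by the flow. Questions of Gromov~\cite[Section~3.1.3]{Gr4} on quantitative versions and on weaker modes of convergence have recently been treated by \textsc{Mazurowski \& Yao}~\cite{MY1,MY2} and \textsc{Lee}~\cite{Le}. These works concern lower bounds on the scalar curvature.

Weak convergence of the full curvature tensor along noncollapsed sequences was proved by \textsc{Honda}~\cite{Ho} under two-sided Ricci bounds and by \textsc{Lebedeva \& Petrunin}~\cite{LP} under a lower sectional curvature bound. Such results identify the barycenter of the Young measure, which is enough for convex conditions. Under integral bounds, the usual way to control the quadratic term in~\eqref{eq:Rm} is a good gauge: harmonic coordinates (see~\cite{Pe}) or the Coulomb gauge of \textsc{Uhlenbeck}~\cite{Uh}. These require $p>n/2$ and $p\ge n/2$, respectively. We know of no earlier characterization of the Young measures of curvature tensors, for any exponent.

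On the linear side, the duality between Young measures and quasiconvex integrands is due to \textsc{Kinderlehrer \& Pedregal}~\cite{KP} for gradients and to \textsc{Fonseca \& M\"uller}~\cite{FM} for constraints of constant rank. \textsc{Rai\c t\u a}~\cite{Ra} formulated it in terms of potentials. The linear part of our proof (Section~\ref{sec:prelim}) follows these papers. In Section~\ref{sec:proof} we reduce to tangent Young measures and glue at the level of potentials, as in the work of \textsc{Arroyo-Rabasa}~\cite{AR}. The new ingredients are the gauge theorem (Theorem~\ref{thm:gauge}) and the resulting linearization estimate (Proposition~\ref{prop:lin}).

\subsection{Comments on the integrability assumption}
Without a bound on the curvature, the limit can gain scalar curvature, by Lohkamp's theorem. The bound we impose is supercritical when $p<n/2$: it does not make the curvature small at small scales. Its role is to make a sum over scales converge, while the smallness at each scale comes from the uniform closeness of the metrics.

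We do not treat $p=1$, and Theorem~\ref{thm:gauge} is false there. To see this, take a two-dimensional cone with a small angle defect $\alpha$, smoothed inside a disc of radius $\varrho$. It is $C\alpha$-close to the Euclidean metric and its curvature has $L^1$ norm at most $C\alpha$. By Stokes' theorem on circles, the connection form of every smooth orthonormal frame satisfies $\int|\omega|^2\ge c\alpha^2\log(1/\varrho)$. We also do not treat unbounded sets $K$ in the absence of an $L^p$ bound.

\subsection{Set-up and main results}
Throughout, $M$ is a compact smooth $n$-manifold, possibly with boundary, and all metrics are smooth. Our sign convention makes $\Rm_{1212}$ a sectional curvature. We consider two cases at the same time:
\begin{itemize}
\item[(R)] $n\ge2$, $S(g)\coloneqq\Rm(g)$, and $V$ is the space of algebraic curvature tensors on $\R^n$;
\item[(E)] $n\ge3$, $S(g)\coloneqq\Ric(g)-\frac12\Sc(g)\,g$, and $V=\Sym_n$ is the space of symmetric matrices.
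\end{itemize}
In case (E), a bound on $S(g)$ is equivalent to a bound on $\Ric(g)$, and nothing is assumed about the Weyl tensor. We write $\B$ for the linearization of $S$ at the Euclidean metric $\delta$. Thus $\B=\Rl$ in case (R), and $\B h$ is the Euclidean Einstein contraction of $\Rl h$ in case (E).

Let $Q=(-\frac12,\frac12)^n$, and let $C_p$ be the space of continuous $f:V\to\R$ with $|f(z)|\le C(1+|z|^p)$. All integrands below belong to $C_p$ for some finite $p$.

\begin{definition}
The \emph{quasiconvex envelope} of an integrand $f$ is
\[
\Qc f(z)\coloneqq\inf\Big\{\int_Qf(z+\B h)\dd y\ :\ h\in C_c^\infty(Q;\Sym_n)\Big\},
\]
and $f$ is \emph{quasiconvex} if $\Qc f=f$. The \emph{quasiconvex hull} of a non-empty compact set $K\subset V$ is
\[
K^\qc\coloneqq\big\{z\in V: f(z)\le\max\nolimits_Kf\text{ for all quasiconvex }f\big\}.
\]
\end{definition}

Given a metric $g$, we fix finitely many disjoint open sets that cover $M$ up to a null set, and on each of them a $g$-orthonormal frame that extends smoothly to a neighborhood of its closure. In these frames, tensors such as $S(g_k)$ become maps $M\to V$. We say that they \emph{generate} a weak-$*$ measurable family $\nu=(\nu_x)_{x\in M}$ of probability measures on $V$ if
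\[
\int_M\varphi\, f(S(g_k))\dd V_g\to\int_M\varphi(x)\langle f,\nu_x\rangle\dd V_g\qquad\text{for all }\varphi\in C(M),\ f\in C_c(V).
\]
The class of quasiconvex integrands is $O(n)$-invariant (Lemma~\ref{lem:dual}), so the choice of frames does not affect the following statement.

\begin{theorem}\label{thm:char}
Let $1<p<\infty$, let $g$ be a metric on $M$, and let $\nu$ be a weak-$*$ measurable family of probability measures on $V$. The following are equivalent:
\begin{enumerate}[(a)]
\item $\nu$ is generated by $S(g_k)$, where $g_k\to g$ uniformly and $\sup_k\|S(g_k)\|_{L^p}<\infty$;
\item $\int_M\langle|\cdot|^p,\nu_x\rangle\dd V_g<\infty$ and, at almost every $x\in M$,
\[
\langle\id,\nu_x\rangle=S(g)(x)\quad\text{and}\quad f(S(g)(x))\le\langle f,\nu_x\rangle\ \text{ for all quasiconvex }f\in C_p;
\]
\item $\nu$ is generated by $S(g_k)$, where $g_k\to g$ in $C^1$ and $\{|S(g_k)|^p\}$ is equi-integrable.
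\end{enumerate}
If these hold then, at almost every $x$ where $\nu_x$ has compact support, the inequality in {\upshape(b)} holds for all quasiconvex integrands.
\end{theorem}

\begin{remark}
In particular, $S(g_k)\rightharpoonup S(g)$ weakly in $L^p$ for every sequence as in (a).
\end{remark}

For an $O(n)$-invariant integrand $f$ we set
\[
I_f(g)\coloneqq\int_Mf(S(g))\dd V_g,
\]
where the curvature of each metric is read in that metric's own orthonormal frames. The same convention applies to $\dist(S(g),K)$ for an $O(n)$-invariant set $K$.

\begin{theorem}\label{thm:relax}
Let $1<p<\infty$ and let $f\in C_p$ be $O(n)$-invariant, with $f(z)\ge c|z|^p-C$ for some $c>0$. Then, for every metric $g$,
\[
\inf\Big\{\liminf_{k\to\infty}I_f(g_k)\ :\ g_k\to g\text{ uniformly}\Big\}=I_{\Qc f}(g).
\]
The functional $I_f$ is lower semicontinuous under uniform convergence if and only if $f$ is quasiconvex.
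\end{theorem}

\begin{theorem}\label{thm:closure}
Let $1<p<\infty$ and let $K\subset V$ be non-empty, compact and $O(n)$-invariant. A metric $g$ is a uniform limit of metrics $g_k$ with
\[
\dist(S(g_k),K)\to0\quad\text{in }L^p(M)
\]
if and only if $S(g)\in K^\qc$ everywhere on $M$.
\end{theorem}

\begin{remark}
The answer does not depend on $p$. For the exact condition $S(g_k)\in K$ the theorem gives one implication: every uniform limit has curvature in $K^\qc$. In particular, the exact condition is $C^0$-closed whenever $K=K^\qc$.
\end{remark}

These results rest on the following gauge theorem. We write $B_r$ for the ball of radius $r$ about the origin in $\R^n$. A coframe $e^a=e_{ai}\,dx^i$ is identified with the matrix field $e=(e_{ai})$. Its connection forms are $\omega_{ab}(Y)=g(e_a,\nabla_Ye_b)$, where $(e_a)$ is the dual frame.

\begin{theorem}\label{thm:gauge}
For $n\ge2$ and $1<p<\infty$ there are $\kappa_0>0$ and $C<\infty$ with the following property. If $g$ is a metric on $B_4$ with
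\[
\kappa\coloneqq\|g-\delta\|_{L^\infty(B_4)}+\|\Ric(g)\|_{L^p(B_4)}\le\kappa_0,
\]
then there is a smooth $g$-orthonormal coframe $e$ on $B_1$ such that
\[
\|\omega\|_{L^2(B_1)}+\|e-I\|_{L^2(B_1)}\le C\kappa.
\]
\end{theorem}

\section{Examples}\label{sec:ex}

In both cases the fields $\B h$ are annihilated by a first-order operator $\A$, and the symbols satisfy
\begin{equation}\label{eq:exact}
\im\mathbb B(\xi)=\ker\mathbb A(\xi),\qquad\dim\ker\mathbb A(\xi)=\tfrac12n(n-1)\qquad\text{for all }\xi\ne0.
\end{equation}
In particular, both operators have constant rank. We denote by $\Lambda\coloneqq\bigcup_{\xi\neq0}\ker\mathbb A(\xi)$ the wave cone. By $O(n)$-equivariance it suffices to check~\eqref{eq:exact} for $\xi=(1,0,\dots,0)$. We write $h'=(h_{jl})_{j,l\ge2}$.

\begin{enumerate}[(a)]\setlength{\itemsep}{6pt}
\item The Riemann tensor. Here $(\A z)_{ijklm}=\partial_mz_{ijkl}+\partial_kz_{ijlm}+\partial_lz_{ijmk}$. A tensor $z\in V$ lies in $\ker\mathbb A(\xi)$ if and only if $z_{ijkl}=0$ whenever $k,l\ge2$. It is then determined by the symmetric matrix $(z_{1j1l})_{j,l\ge2}$. For $z=\mathbb B(\xi)h$ this matrix is $-\frac12h'$, which proves~\eqref{eq:exact}.

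\item The Einstein tensor. Here $\A=\Div$, and $\ker\mathbb A(\xi)$ consists of the symmetric matrices with vanishing first row. The matrix $\mathbb B(\xi)h$ has this form, with remaining block $-\frac12(h'-(\tr h')I)$. This block is arbitrary because $n\ge3$. The wave cone is the set of singular symmetric matrices.

\item Constant fields. Every $z\in V$ equals $\B h$ for a homogeneous quadratic polynomial $h$. In case (R) take $h_{ik}=-\frac13z_{ijkl}x^jx^l$, and in case (E) use that the Einstein contraction is onto. Hence $z$ is the value of $S(g)$ at some point, for some metric $g$ on $M$. Since $h$ is a sum of terms $(\xi\cdot x)^2h_0$, it also follows that $\Lambda$ spans $V$.

\item Quasiconvex integrands. Convex integrands are quasiconvex. For $n=2$ there are no others, since $\Lambda=V$ (see Lemma~\ref{lem:env}). In case (E), \textsc{Tartar}'s form~\cite{Ta}
\[
q(z)\coloneqq(n-1)|z|^2-(\tr z)^2
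\]
is non-negative on singular matrices, hence quasiconvex by Plancherel's theorem. It is not convex, since $q(I)=-n$. If $P$ is the Schouten tensor, then $S(g)=(n-2)(P-(\tr P)g)$, and therefore
\begin{equation}\label{eq:sigma}
q(S(g))=-2(n-1)(n-2)^2\sigma_2(g),\qquad\sigma_2(g)\coloneqq\tfrac12\big((\tr P)^2-|P|^2\big).
\end{equation}
\end{enumerate}

\section{Applications}

In this section we take Theorem~\ref{thm:char} and the linear results of Section~\ref{sec:prelim} for granted.

\subsection{Proof of Theorem~\ref{thm:relax}}
Since $f$ is bounded below, Lemmas~\ref{lem:env} and~\ref{lem:dual} show that $\Qc f\in C_p$ is quasiconvex and $O(n)$-invariant.

Let $g_k\to g$ uniformly. To prove the lower bound we may assume that $I_f(g_k)$ has a finite limit. Then $S(g_k)$ is bounded in $L^p$ and a subsequence generates some $\nu$. We can choose $g_k$-orthonormal frames that converge uniformly to the fixed frames, and the components of $S(g_k)$ in them generate the same $\nu$. Hence
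\[
\lim_kI_f(g_k)\ge\int_M\langle f,\nu_x\rangle\dd V_g\ge\int_M\langle\Qc f,\nu_x\rangle\dd V_g\ge I_{\Qc f}(g).
\]

For the upper bound let $\eta>0$. Each $z\in V$ has a test field $h$ with $\int_Qf(z+\B h)<\Qc f(z)+\eta$, and this inequality persists near $z$. Since $S(g)$ is bounded, we can choose such a field $h_x$ for $z=S(g)(x)$ measurably, using only finitely many different fields. Let $\nu_x$ be the distribution of $S(g)(x)+\B h_x$ on $Q$. This family satisfies (b) of Theorem~\ref{thm:char}. The sequence given by (c) then satisfies $\lim_kI_f(g_k)\le I_{\Qc f}(g)+\eta\operatorname{vol}_g(M)$.

Finally, $I_f$ is lower semicontinuous if and only if $I_f=I_{\Qc f}$. By Example (c), and since $f\ge\Qc f$ are continuous, this is equivalent to $f=\Qc f$. \qed

\subsection{Proof of Theorem~\ref{thm:closure}}
Let $f=\dist(\cdot,K)^p$. Its envelope is non-negative, quasiconvex and zero on $K$, hence zero on $K^\qc$. If $S(g)\in K^\qc$, Theorem~\ref{thm:relax} and a diagonal argument give the required sequence.

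Conversely, given such a sequence, $S(g_k)$ is bounded in $L^p$ and a subsequence generates a family $\nu$ supported in $K$. The last assertion of Theorem~\ref{thm:char} gives $S(g)\in K^\qc$ almost everywhere. Since $K^\qc$ is closed and $O(n)$-invariant, this holds everywhere. \qed

\subsection{Prescribed Ricci eigenvalues}
Recall that $\mu\in\R^n$ is \emph{majorized} by $\lambda\in\R^n$ if, for each $j$, the sum of the $j$ largest entries of $\mu$ is at most that of $\lambda$, with equality for $j=n$.

\begin{corollary}
Let $n\ge3$, $1<p<\infty$ and $\lambda_1\ge\dots\ge\lambda_n$. A metric $g$ is a uniform limit of metrics whose ordered Ricci eigenvalues converge to $\lambda$ in $L^p$ if and only if its Ricci eigenvalues are everywhere majorized by $\lambda$.
\end{corollary}

\begin{proof}
We use case (E), with $K$ the set of matrices with spectrum $\lambda'$, where $\lambda'_i=\lambda_i-\frac12\sum_j\lambda_j$. We must show that $K^\qc$ consists of the matrices whose spectrum is majorized by $\lambda'$. One inclusion holds because the trace is linear and the sum of the $j$ largest eigenvalues is convex.

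For the other, recall that a vector majorized by $\lambda'$ is obtained from $\lambda'$ in finitely many steps, each replacing a vector by a convex combination of itself and the vector with two entries exchanged~\cite[Lemma~2.B.1]{MOA}. The two corresponding diagonal matrices are conjugate, and their difference has rank at most $2<n$, so it lies in $\Lambda$. By Lemma~\ref{lem:env} and $O(n)$-invariance, each step stays in $K^\qc$.
\end{proof}

For instance, a three-dimensional metric is a uniform limit of metrics whose curvature approaches that of the unit cylinder $\mathbb S^2\times\R$ in $L^p$ exactly when it has non-negative sectional curvature and $\Sc\equiv2$. This includes a round sphere.

\subsection{A non-convex closed condition}
For $c<0$, the set of curvature tensors with $\sigma_2\ge c$ is connected and not convex.

\begin{corollary}
Let $n\ge3$ and $c\in\R$. If $g_k\to g$ uniformly, $\Ric(g_k)$ is bounded in $L^2$, and $\sigma_2(g_k)\ge c$, then $\sigma_2(g)\ge c$.
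\end{corollary}

\begin{proof}
By~\eqref{eq:sigma}, a subsequence of the Einstein tensors generates a Young measure supported in $\{q\le-2(n-1)(n-2)^2c\}$. Apply Theorem~\ref{thm:char} with $p=2$ and $f=q$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

This section contains the linear theory. The arguments are those of~\cite{KP,FM,Ra}. We include them because we need a slightly weaker form of the constraint in Lemma~\ref{lem:approx}.

Let $\Hc$ be the set of distributions on $Q$ of the fields $\B h$ with $h\in C_c^\infty(Q;\Sym_n)$. Let $\Hc_p$ be its closure in the Wasserstein distance $W_p$, which metrizes the convergence of probability measures against all $f\in C_p$. A \emph{copy} of $h$ on the cube $y_0+rQ$ is the field $r^2h((y-y_0)/r)$. Its image under $\B$ has the same distribution on that cube as $\B h$ has on $Q$.

\begin{lemma}\label{lem:env}
Let $f\in C_p$. Either $\Qc f\equiv-\infty$, or $\Qc f$ is a quasiconvex element of $C_p$. Quasiconvex integrands are convex along lines with direction in $\Lambda$.
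\end{lemma}

\begin{proof}
The function $\Qc f\le f$ is upper semicontinuous. Fix $z$, a test field $h$, and a continuous function $\phi>\Qc f(z+\B h)$ on $\overline Q$. Each $y\in Q$ has a test field $h_y$ with $\int_Qf(z+\B h(y)+\B h_y)<\phi(y)$. If we add to $h$ a copy of $h_y$ on a sufficiently small cube $Q'$ centered at $y$, the integral of $f$ over $Q'$ becomes less than $\int_{Q'}\phi$. Vitali's covering theorem gives $\Qc f(z)\le\int_Q\phi$, and hence
\[
\Qc f(z)\le\int_Q\Qc f(z+\B h)\dd y.
\]
A mean-zero probability measure carried by two points of a line $\R b$, $b\in\Lambda$, is a limit of elements of $\Hc$ with uniformly bounded supports. These come from cutting off rapidly oscillating plane waves, by~\eqref{eq:exact}. Thus $\Qc f$ is convex in the directions of $\Lambda$. Since $\Lambda$ contains a basis, $\Qc f$ is separately convex. It is therefore identically $-\infty$, or finite and locally Lipschitz. In the second case the upper bound $C(1+|z|^p)$ implies a lower bound of the same order.
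\end{proof}

\begin{lemma}\label{lem:dual}
Let $1<p<\infty$.
\begin{enumerate}[(i)]
\item $\Hc_p$ is convex and $O(n)$-invariant. It contains the distribution of every mean-zero $v\in L^p(\mathbb T^n;V)$ with $\A v=0$.
\item A probability measure $\mu$ with finite $p$-th moment lies in $\Hc_p$ if and only if $f(0)\le\langle f,\mu\rangle$ for all quasiconvex $f\in C_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Convexity and invariance follow by packing $Q$ with copies, or rotated copies, of test fields. For the last part of (i) we may assume by mollification that $v$ is smooth. By~\eqref{eq:exact} and Fourier series, $v=\B h$ with $h$ smooth and periodic. The test fields $\chi_m\,m^{-2}h(m\,\cdot)$, where $\chi_m$ cuts off a boundary layer of width $m^{-1/2}$, recover the distribution of $v$.

In (ii) the necessity is clear. If $\mu\notin\Hc_p$, the Hahn--Banach theorem gives $f\in C_p$ with
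\[
\langle f,\mu\rangle<\inf_{\mu'\in\Hc}\langle f,\mu'\rangle=\Qc f(0).
\]
By Lemma~\ref{lem:env}, $\Qc f\in C_p$ is quasiconvex. Since $\Qc f\le f$, it violates the inequality in (ii).
\end{proof}

\begin{lemma}\label{lem:approx}
Let $1<p,s<\infty$. Let $\{v_j\}$ be bounded in $L^p(B_1;V)$ and generate a homogeneous Young measure $\mu$ with mean zero and finite $s$-th moment. If
\[
\A v_j=\Div\rho_j\quad\text{in }B_1,\qquad\rho_j\to0\quad\text{in }L^1(B_1),
\]
then $\mu\in\Hc_s$.
\end{lemma}

\begin{proof}
Restrict to a cube in $B_1$ and rescale it to $Q$. Let $w_j=v_j\mathbf 1_{\{|v_j|\le M_j\}}$, where $M_j\to\infty$ so slowly that $\int_Q|w_j|^s\to\langle|\cdot|^s,\mu\rangle$. Then $w_j-v_j\to0$ in $L^1$. Consequently $\{w_j\}$ generates $\mu$, $\{|w_j|^s\}$ is equi-integrable, $w_j\rightharpoonup0$ in $L^s$, and $\A w_j=\Div\rho_j'$ with $\rho_j'\to0$ in $L^1$.

Let $T$ be the Fourier multiplier on $\mathbb T^n$ whose symbol is the Moore--Penrose inverse of the symbol of $\A$. By~\eqref{eq:exact}, this symbol is smooth and homogeneous of degree $-1$ away from the origin, and $\A T\A=\A$. For $\chi\in C_c^\infty(Q;[0,1])$,
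\[
T\A(\chi w_j)=T\Div(\chi\rho_j')-T(\rho_j'\nabla\chi)+T\big(\mathbb A(\nabla\chi)w_j\big).
\]
All three terms tend to zero in measure: $T\Div$ is of weak type $(1,1)$, and $T$ is bounded on $L^1$ and compact on $L^s$. The operator $T\A$ is bounded on $L^s$ and on $L^{2s}$, so it preserves $s$-equi-integrability. Therefore $T\A(\chi w_j)\to0$ in $L^s$.

By Lemma~\ref{lem:dual}(i), the distribution of $\chi w_j-T\A(\chi w_j)-\int_Q\chi w_j$ lies in $\Hc_s$. It converges in $W_s$ to the distribution of $\chi(y)z$ under $dy\otimes\mu$. Now let $\chi\uparrow1$.
\end{proof}

\section{Proof of the gauge theorem}

We construct the frame by running the Ricci flow for unit time, choosing a smooth frame there, and transporting it back. We use the Ricci--DeTurck flow
\begin{equation}\label{eq:RDT}
\partial_tg=-2\Ric(g)+\mathcal L_Xg,\qquad X^k=g^{ab}\Gamma^k_{ab}.
\end{equation}
With $h=g-\delta$ and $L\coloneqq\partial_t-g^{ab}\partial_a\partial_b$, it takes the form $Lh=O(|\partial h|^2)$. Here $\partial$ denotes Euclidean derivatives, while $\nabla$ is the Levi-Civita connection of $g(t)$.

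\begin{theorem}[{\cite[Theorem~4.3]{KL}, see also~\cite{Si}}]\label{thm:KL}
There are $\varepsilon_n>0$ and $C_n$ with the following property. If $h_0\in C_c^\infty(\R^n;\Sym_n)$ and $\|h_0\|_\infty\le\varepsilon_n$, then~\eqref{eq:RDT} has a solution $g=\delta+h$ on $\R^n\times[0,\infty)$ with $h(0)=h_0$ and
\[
|\partial^jh(\cdot,t)|\le C_n\|h_0\|_\infty\,t^{-j/2}\qquad(j=0,1,2,3).
\]
\end{theorem}

Since $h_0$ is smooth, the solution is smooth up to $t=0$ by parabolic regularity.

\begin{proof}[Proof of Theorem~\ref{thm:gauge}]
We may assume that $p\le2$ and $\kappa>0$. Constants depend only on $n$ and $p$. Multiply $g-\delta$ by a cut-off function in $C_c^\infty(B_4;[0,1])$ that equals $1$ on $B_3$, and let $g(t)$ be the flow given by Theorem~\ref{thm:KL}. For $0<t\le1$,
\begin{equation}\label{eq:point}
|h|+t^{1/2}|\partial h|+t|\Ric|+t^{3/2}|\nabla\Ric|\le C\kappa.
\end{equation}
In particular, the norms and volume forms of $g(t)$ and $\delta$ are comparable. Let $\Phi_t$ solve $\partial_t\Phi_t=-X\circ\Phi_t$ with $\Phi_0=\id$. Then $\tilde g(t)=\Phi_t^*g(t)$ is a Ricci flow. Since $|X|\le C\kappa t^{-1/2}$, we have $\Phi_t(B_1)\subset B_2$ for $t\le1$ if $\kappa_0$ is small.

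\smallskip
\emph{Step 1. A differential inequality.} Since $\Delta_g=g^{ab}\partial_a\partial_b-X^k\partial_k$, the operator $L$ corresponds under $\Phi_t$ to the heat operator of $\tilde g$. Hence
\[
L|\Ric|^2=-2|\nabla\Ric|^2+4\Rm_{ikjl}\Ric^{ij}\Ric^{kl}.
\]
Define
\begin{gather*}
u=(|\Ric|^2+\kappa^2)^{1/2},\qquad D=u^{p-2}|\nabla\Ric|^2,\qquad H=u^p|\partial h|^2,\\
Z=2p\,u^{p-2}\Rm_{ikjl}\Ric^{ij}\Ric^{kl}.
\end{gather*}
The chain rule and the inequality $|\nabla u|\le|\nabla\Ric|$ give
\[
Lu^p=\tfrac p2u^{p-2}Lu^2+p(2-p)u^{p-2}|\nabla u|^2\le-p(p-1)D+Z.
\]
As in~\cite{Si}, we use a function of $|h|^2$ as a weight. Let $\psi=1+N|h|^2$. The number $N=N(n,p)\ge1$ is fixed below, and $\kappa_0$ is then taken so small that $N|h|\le1$. No constant $C$ in Steps~1 and~2 depends on $N$. We have $1\le\psi\le2$ and $|\partial\psi|\le2|\partial h|$. For small $\kappa_0$ we also have
\[
L\psi=2N\big(h\cdot Lh-g^{ab}\partial_ah\cdot\partial_bh\big)\le-N|\partial h|^2.
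\]
Therefore
\begin{align}
L(\psi u^p)&\le-p(p-1)D-NH+C\sqrt{DH}+\psi Z,\label{eq:Lpsi}\\
|\partial(\psi u^p)|+|\partial(\psi u^{p-2}\Ric^{ij}\Ric^{kl})|&\le Cu^{p/2}\big(\sqrt D+\sqrt H\big).\label{eq:grad}
\end{align}

\smallskip
\emph{Step 2. The $L^p$ bound propagates.} Fix $\chi\in C_c^\infty(B_3;[0,1])$ with $\chi=1$ on $B_2$, and let $E(t)=\int\chi^8\psi u^p\dd x$. Then
\[
E'=\int\chi^8L(\psi u^p)\dd x+\int\chi^8g^{ab}\partial_a\partial_b(\psi u^p)\dd x.
\]
We integrate by parts once in the last integral. In $\int\chi^8\psi Z$ we write $\Rm=\Rl h+O(|\partial h|^2)$, by~\eqref{eq:Rm}, and move one derivative off $\Rl h$. By~\eqref{eq:grad}, each of these two integrals is at most
\[
C\int\chi^8\big(\sqrt{DH}+H\big)\dd x+C\int\chi^7u^{p/2}\big(\sqrt D+\sqrt H\big)\dd x.
\]
We now fix $N$ so large that~\eqref{eq:Lpsi} and Young's inequality yield
\begin{equation}\label{eq:E}
E'+\frac{p(p-1)}2\int\chi^8D\dd x\le C\int\chi^6u^p\dd x\le C\Big(\frac\kappa t\Big)^{p/4}E^{3/4}.
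\end{equation}
The last step uses $u\le C\kappa/t$ and H\"older's inequality. Thus $(E^{1/4})'\le C(\kappa/t)^{p/4}$, which is integrable on $(0,1)$. Since $E(0)\le C\kappa^p$, we get $E\le C\kappa^p$ on $[0,1]$. Integrating~\eqref{eq:E} then gives $\int_0^1\int\chi^8D\le C\kappa^p$. Using $u^{2-p}\le C(\kappa/t)^{2-p}$, we obtain
\[
\int_0^1t^{2-p}\|\nabla\Ric\|_{L^2(B_2)}^2\dd t\le C\kappa^2.
\]
As $p>1$, the function $t^{p-2}$ is integrable, and the Cauchy--Schwarz inequality leads to
\begin{equation}\label{eq:diss}
\sup_{0\le t\le1}\|\Ric\|_{L^p(B_2)}+\int_0^1\|\nabla\Ric\|_{L^2(B_2)}\dd t\le C\kappa.
\end{equation}

\smallskip
\emph{Step 3. Transport of a frame.} In this step all geometric quantities refer to $\tilde g(t)$ on $B_1$. The curvature bounds in~\eqref{eq:point} and~\eqref{eq:diss} remain valid, because $\Phi_t$ is an isometric embedding into $(B_2,g(t))$. At $t=1$ take the pull-back by $\Phi_1$ of the coframe with matrix $g(1)^{1/2}$. By~\eqref{eq:point}, its connection forms satisfy $|\omega(1)|\le C\kappa$. Extend the dual frame to $0\le t\le1$ by solving $\partial_te_a=\Ric(e_a)$, which preserves orthonormality (Uhlenbeck's trick, see~\cite{Ha}). The variation formula for the Levi-Civita connection gives
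\[
\partial_t\omega_{ab}(Y)=(\nabla_{e_a}\Ric)(Y,e_b)-(\nabla_{e_b}\Ric)(Y,e_a).
\]
Hence $w=|\omega|_{\tilde g}$ satisfies
\begin{equation}\label{eq:w}
|\partial_tw|\le C|\Ric|\,w+C|\nabla\Ric|.
\end{equation}
For small $\kappa_0$, \eqref{eq:point} and~\eqref{eq:w} imply $\partial_t(t^{1/4}w)\ge-C\kappa t^{-5/4}$. Integrating over $[t,1]$, we find that $w\le C\kappa t^{-1/2}$.

Let $y(t)=\kappa^2+\int_{B_1}w^2\dd V_{\tilde g(t)}$ and $p'=p/(p-1)$. By H\"older's inequality, \eqref{eq:diss} and the pointwise bound on $w$,
\[
\int_{B_1}|\Ric|\,w^2\dd V_{\tilde g}\le\|\Ric\|_{L^p}\,\|w\|_{L^\infty}^{2/p}\,y^{1/p'}\le C\kappa\,t^{-1/p}\kappa^{2/p}y^{1/p'}\le C\,t^{-1/p}y.
\]
Since $\partial_t\dd V_{\tilde g}=-\Sc\dd V_{\tilde g}$, it follows from~\eqref{eq:w} that
\[
|(\sqrt y)'|\le Ct^{-1/p}\sqrt y+C\|\nabla\Ric\|_{L^2}.
\]
The coefficient $t^{-1/p}$ is integrable and $y(1)\le C\kappa^2$. Gronwall's lemma and~\eqref{eq:diss} give $y(0)\le C\kappa^2$. Since $\tilde g(0)=g$ on $B_1$, we have found a smooth $g$-orthonormal coframe $e$ with $\|\omega\|_{L^2(B_1)}\le C\kappa$.

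\smallskip
\emph{Step 4. Alignment with the coordinates.} The coframe is positively oriented and $e^Te=g$, so $\dist(e,SO(n))\le C\kappa$. Moreover, $de^a=-\omega_{ab}\wedge e^b$ has $L^2$ norm at most $C\kappa$. The Poincar\'e lemma with $L^2$ bounds on a ball~\cite{IL} gives $\phi\in W^{1,2}(B_1;\R^n)$ with $\|e-D\phi\|_{L^2}\le C\kappa$. By the rigidity theorem of \textsc{Friesecke, James \& M\"uller}~\cite[Theorem~3.1]{FJM}, there is a constant $R\in SO(n)$ with
\[
\|D\phi-R\|_{L^2(B_1)}\le C\|\dist(D\phi,SO(n))\|_{L^2(B_1)}\le C\kappa.
\]
Replacing $e$ by $R^Te$ does not change $|\omega|$, and completes the proof.
\end{proof}

\section{Linearization of the curvature}

We now show that, up to errors of higher order, the curvature obeys the linearized Bianchi identity and agrees weakly with its linearization. The statement refers to the original coordinates.

\begin{proposition}\label{prop:lin}
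Let $1<p\le2$ and $\sigma=2(p-1)/p$. There are $\kappa_1>0$ and $C<\infty$ with the following property. If $g=\delta+h$ is a metric on $B_4$ with
\[
\kappa\coloneqq\|h\|_{L^\infty(B_4)}+\|S(g)\|_{L^p(B_4)}\le\kappa_1,
\]
then the coordinate components of $S(g)$ satisfy:
\begin{enumerate}[(i)]
\item $\A S(g)=\Div\rho$ in $B_1$, where $\|\rho\|_{L^1(B_1)}\le C\kappa^{1+\sigma}$;
\item $\big|\int(S(g)-\B h)\,\varphi\dd x\big|\le C\kappa^{1+\sigma}\|\varphi\|_{C^2}$ for all $\varphi\in C_c^\infty(B_1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases $|\Ric|\le C|S(g)|$, so Theorem~\ref{thm:gauge} provides a coframe $e=I+\alpha$. We write $\mathcal O$ for any field whose $L^1(B_1)$ norm is at most $C\kappa^{1+\sigma}$. Since $\alpha$ is bounded and $p'\ge2$, we have $\|\alpha\|_{L^{p'}}\le C\kappa^{2/p'}=C\kappa^\sigma$. As $\sigma\le1$, it follows that
\begin{equation}\label{eq:O}
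|\omega|^2+|\alpha||\omega|+|\alpha|^2+|\alpha||S(g)|=\mathcal O.
\end{equation}
We use the structure equations
\[
de^a=-\omega_{ab}\wedge e^b,\qquad\Omega_{ab}\coloneqq\Rm(e_a,e_b,\cdot,\cdot)=d\omega_{ab}+\omega_{ac}\wedge\omega_{cb}.
\]

\emph{Step 1. The connection.} Write $\omega_{ab}=\omega_{abj}\,dx^j$ and $\alpha=\alpha^++\alpha^-$, with $\alpha^+$ symmetric and $\alpha^-$ antisymmetric. The first structure equation reads
\[
\partial_j\alpha_{ai}-\partial_i\alpha_{aj}=\omega_{aji}-\omega_{aij}+\mathcal O.
\]
Since $\omega_{abj}$ is antisymmetric in $a$ and $b$, this linear system determines it:
\[
\omega_{abj}=\partial_b\alpha^+_{aj}-\partial_a\alpha^+_{bj}-\partial_j\alpha^-_{ab}+\mathcal O.
\]
Also $h=2\alpha^++\alpha^T\alpha=2\alpha^++\mathcal O$. The term $\alpha^-$ disappears under $d$, and so
\begin{equation}\label{eq:domega}
(d\omega_{ab})_{kl}=(\Rl h)_{abkl}+\partial\mathcal O+\partial^2\mathcal O,
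\end{equation}
where $\partial^j\mathcal O$ stands for a sum of $j$-th order derivatives of fields $\mathcal O$.

\smallskip
\emph{Step 2. Case} (R). We have $|e_a-\partial_a|\le C|\alpha|$. By~\eqref{eq:O} and the second structure equation,
\[
\Rm_{abkl}=(\Omega_{ab})_{kl}+\mathcal O=(d\omega_{ab})_{kl}+\mathcal O.
\]
The operator $\A$ is the exterior derivative in the indices $k,l$, so this proves (i). Together with~\eqref{eq:domega} it proves (ii).

\smallskip
\emph{Step 3. Case} (E). Now $\Rm$ is not controlled, and we use instead the Sparling form of the Einstein tensor (see~\cite{DM}). Let $\epsilon$ be the permutation symbol and let $\iota$ denote interior multiplication. For a constant $c_n\ne0$ there is the algebraic identity
\begin{equation}\label{eq:einstein}
\epsilon_{abci_4\dots i_n}\,\Omega_{bc}\wedge e^{i_4}\wedge\dots\wedge e^{i_n}=c_n\,S(g)(e_a,e_b)\,\iota_{e_b}(e^1\wedge\dots\wedge e^n).
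\end{equation}
Let $U_a=\epsilon_{abci_4\dots i_n}\,\omega_{bc}\wedge e^{i_4}\wedge\dots\wedge e^{i_n}$. By the structure equations, the left-hand side of~\eqref{eq:einstein} is $dU_a+O(|\omega|^2)$. With~\eqref{eq:O} this gives
\[
c_n\,S(g)_{ab}\,\iota_{\partial_b}(dx^1\wedge\dots\wedge dx^n)=dU_a+\mathcal O.
\]
Applying $d$ proves (i). Replacing each $e^i$ by $dx^i$ changes $U_a$ by a field $\mathcal O$. Hence, by~\eqref{eq:domega} and by~\eqref{eq:einstein} for the algebraic curvature tensor $\Rl h$ and the coframe $(dx^i)$,
\[
dU_a=c_n\,(\B h)_{ab}\,\iota_{\partial_b}(dx^1\wedge\dots\wedge dx^n)+\partial\mathcal O+\partial^2\mathcal O.
\]
This proves (ii).
\end{proof}

\section{Proof of the characterization}\label{sec:proof}

We now prove Theorem~\ref{thm:char}. The implication (c)$\Rightarrow$(a) is trivial. Normal coordinates at a point always refer to $g$ and to the fixed frame at that point.

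\subsection{Necessity: (a)$\Rightarrow$(b)}
The moment bound follows from the $L^p$ bound on $S(g_k)$. Passing to a subsequence, we may assume that $|S(g_k)|^p\dd V_g$ converges weakly-$*$ to a finite measure $\lambda$. Almost every $x_0\in M$ has the following properties: it is an interior point near which the frame is smooth, $\lambda$ has finite upper density at $x_0$, and $x_0$ is a Lebesgue point of $x\mapsto\langle f,\nu_x\rangle$ for all $f$ in a countable dense subset of $C_c(V)$. Fix such a point, and use normal coordinates there.

\smallskip
\emph{Step 1. Blow-up.} Let $r_j\downarrow0$. By a diagonal argument we can choose $k_j$ so large that $\|g_{k_j}-g\|_\infty\le r_j^3$, and so that the fields
\[
v_j(y)\coloneqq S(g_{k_j})(r_jy)
\]
are bounded in $L^p(B_4)$ and generate the homogeneous Young measure $\nu_{x_0}$. Here we may use coordinate components, because they differ from frame components by a factor $I+O(r_j)$.

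Let $\delta+h_j$ be the metric on $B_4$ with components $g_{k_j}(r_jy)$. Then $S(\delta+h_j)=r_j^2v_j$. Moreover, $r_j^{-2}h_j$ converges uniformly to the quadratic term $h_\infty$ of the Taylor expansion of $g$ at $x_0$, and $\B h_\infty=S(g)(x_0)$. For large $j$, Proposition~\ref{prop:lin} applies to $\delta+h_j$ with exponent $\min\{p,2\}$ and with $\kappa\le Cr_j^2$. Dividing its conclusions by $r_j^2$, we obtain
\begin{gather}
\A v_j=\Div\rho_j\quad\text{in }B_1,\qquad\|\rho_j\|_{L^1(B_1)}\le Cr_j^{2\sigma}\to0,\label{eq:blow1}\\
v_j\to\B h_\infty=S(g)(x_0)\quad\text{in the sense of distributions on }B_1.\label{eq:blow2}
\end{gather}

\emph{Step 2. Barycenter and Jensen's inequality.} Since $v_j\rightharpoonup\langle\id,\nu_{x_0}\rangle$ in $L^p$, \eqref{eq:blow2} shows that $\langle\id,\nu_{x_0}\rangle=S(g)(x_0)$. By~\eqref{eq:blow1}, Lemma~\ref{lem:approx} applies to $v_j-S(g)(x_0)$. It shows that the translate of $\nu_{x_0}$ with mean zero lies in $\Hc_s$, for every $1<s<\infty$ such that $\nu_{x_0}$ has finite $s$-th moment. Translates of quasiconvex integrands are quasiconvex, so Lemma~\ref{lem:dual}(ii) gives
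\[
f(S(g)(x_0))\le\langle f,\nu_{x_0}\rangle\qquad\text{for all quasiconvex }f\in C_s.
\]
Taking $s=p$ proves (b). If $\nu_{x_0}$ has compact support then every $s$ is allowed, which proves the last assertion of the theorem. \qed

\subsection{Sufficiency: (b)$\Rightarrow$(c)}
Call a family $(\mu_x)$ \emph{attainable} if there are metrics $g_k\to g$ in $C^1$ such that
\[
\int_MF\big(x,S(g_k)-S(g)\big)\dd V_g\to\int_M\langle F(x,\cdot),\mu_x\rangle\dd V_g
\]
for all continuous $F$ with $|F(x,z)|\le C(1+|z|^p)$. This is $W_p$-convergence of measures on $M\times V$, so attainability is preserved under limits in this metric. Let $\mu_x$ be the translate of $\nu_x$ with mean zero. By (b) and Lemma~\ref{lem:dual}(ii), $\mu_x\in\Hc_p$ for almost every $x$. It suffices to show that $(\mu_x)$ is attainable, since convergence of the $p$-th moments gives the equi-integrability in (c).

\smallskip
\emph{Step 1. Constant families.} Let $U$ be an open set in the interior of $M$, contained in one of the sets that carry the frames. Let $\mu\in\Hc$ be the distribution of $\B h$. By Vitali's theorem we can cover $U$, up to volume $1/k$, by finitely many disjoint sets contained in $U$, each of which is a cube $rQ$ with $r\le1/k$ in normal coordinates about its center. On each cube, add to $g$ the tensor with components $r^2h(y/r)$. For large $k$ this defines a smooth metric $g_k$, with $g_k-g$ compactly supported in $U$ and $\|g_k-g\|_{C^1}\le C/k$.

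On each cube, both $g$ and $g_k$ equal $\delta+O(r^2)$, with first derivatives $O(r)$ and bounded second derivatives. By~\eqref{eq:Rm}, in frame components,
\[
S(g_k)-S(g)=(\B h)(y/r)+O(r)
\]
uniformly over the cubes. Since the cubes shrink, $(g_k)$ attains the family that equals $\mu$ on $U$ and $\delta_0$ elsewhere.

\smallskip
\emph{Step 2. Gluing.} Perturbations supported in disjoint open sets do not interact. Hence every family that takes constant values in $\Hc$ on finitely many disjoint sets $U$ as above, and equals $\delta_0$ elsewhere, is attainable. The map $x\mapsto\mu_x$ is measurable with values in the separable metric space $\Hc_p$, in which $\Hc$ is dense, and $\int_MW_p(\mu_x,\delta_0)^p\dd V_g<\infty$. Approximating by simple maps and using the regularity of the volume measure, we find families $(\mu^i_x)$ of the above form with
\[
\int_MW_p(\mu_x,\mu_x^i)^p\dd V_g\to0.
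\]
Therefore $(\mu_x)$ is attainable. \qed

\begin{thebibliography}{99}

\bibitem{AR} A.~Arroyo-Rabasa, \emph{Characterization of generalized Young measures generated by $\mathcal A$-free measures}, Arch. Ration. Mech. Anal. \textbf{242} (2021), 235--325.

\bibitem{Ba} R.~H. Bamler, \emph{A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature}, Math. Res. Lett. \textbf{23} (2016), 325--337.

\bibitem{DM} M.~Dubois-Violette and J.~Madore, \emph{Conservation laws and integrability conditions for gravitational and Yang--Mills field equations}, Comm. Math. Phys. \textbf{108} (1987), 213--223.

\bibitem{FM} I.~Fonseca and S.~M\"uller, \emph{$\mathcal A$-quasiconvexity, lower semicontinuity, and Young measures}, SIAM J. Math. Anal. \textbf{30} (1999), 1355--1390.

\bibitem{FJM} G.~Friesecke, R.~D. James and S.~M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. \textbf{55} (2002), 1461--1506.

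\bibitem{Gr} M.~Gromov, \emph{Dirac and Plateau billiards in domains with corners}, Cent. Eur. J. Math. \textbf{12} (2014), 1109--1156.

\bibitem{Gr4} M.~Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem{Ha} R.~S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986), 153--179.

\bibitem{Ho} S.~Honda, \emph{Spectral convergence under bounded Ricci curvature}, J. Funct. Anal. \textbf{273} (2017), 1577--1662.

\bibitem{IL} T.~Iwaniec and A.~Lutoborski, \emph{Integral estimates for null Lagrangians}, Arch. Ration. Mech. Anal. \textbf{125} (1993), 25--79.

\bibitem{KP} D.~Kinderlehrer and P.~Pedregal, \emph{Gradient Young measures generated by sequences in Sobolev spaces}, J. Geom. Anal. \textbf{4} (1994), 59--90.

\bibitem{KL} H.~Koch and T.~Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. \textbf{16} (2012), 209--235.

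\bibitem{LP} N.~Lebedeva and A.~Petrunin, \emph{Curvature tensor of smoothable Alexandrov spaces}, arXiv:2202.13420.

\bibitem{Le} M.-C. Lee, \emph{Quantification of scalar curvature under $C^0$ convergence using smoothing}, arXiv:2604.17759.

\bibitem{Lo} J.~Lohkamp, \emph{Curvature $h$-principles}, Ann. of Math. \textbf{142} (1995), 457--498.

\bibitem{MOA} A.~W. Marshall, I.~Olkin and B.~C. Arnold, \emph{Inequalities: theory of majorization and its applications}, 2nd ed., Springer, 2011.

\bibitem{MY1} L.~Mazurowski and X.~Yao, \emph{Quantification of $C^0$ convergence in dimension three}, arXiv:2604.14087.

\bibitem{MY2} L.~Mazurowski and X.~Yao, \emph{Scalar curvature lower bounds and convergence in measure}, arXiv:2609.34141.

\bibitem{Pe} P.~Petersen, \emph{Convergence theorems in Riemannian geometry}, Comparison Geometry, Math. Sci. Res. Inst. Publ. \textbf{30}, Cambridge Univ. Press, 1997, 167--202.

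\bibitem{Ra} B.~Rai\c t\u a, \emph{Potentials for $\mathcal A$-quasiconvexity}, Calc. Var. Partial Differential Equations \textbf{58} (2019), Paper No.~105.

\bibitem{Si} M.~Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. \textbf{10} (2002), 1033--1074.

\bibitem{Ta} L.~Tartar, \emph{Estimations fines des coefficients homog\'en\'eis\'es}, Ennio De Giorgi Colloquium, Res. Notes in Math. \textbf{125}, Pitman, 1985, 168--187.

\bibitem{Uh} K.~K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\end{thebibliography}

\end{document}
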